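\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\gl}{gldim}
\DeclareMathOperator{\gs}{gs}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\length}{length}
\newcommand{\nvol}{\widehat{\vol}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
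\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Qu}[Thm]{Question}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{setup}[Thm]{Setup}

\title[NCRs of minimal global dimension]{Noncommutative resolutions of minimal global dimension: log terminality and boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an algebra in characteristic zero that is finite over a finitely generated centre. We prove that if the global dimension of $A$ equals its Krull dimension, then the normalized centre has singularities of klt type along its components of top dimension. This removes the Cohen--Macaulay hypothesis from theorems of Stafford--Van den Bergh and Ingalls--Yasuda, and answers a question of Dao, Faber and Ingalls in every dimension. We then prove a boundedness theorem: the rank of a noncommutative crepant resolution bounds the normalized volume of the singularity from below. It follows that, in each dimension, noncommutative crepant resolutions of bounded rank resolve only singularities of bounded multiplicity and embedding dimension, and have only finitely many quivers.
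\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative noetherian ring, $M$ a finitely generated module with full support, and $A=\End_R(M)$. Following \cite{DITV,DFI}, one calls $A$ a noncommutative resolution (NCR) of $R$ if its global dimension is finite. It is a noncommutative crepant resolution (NCCR) if $M$ is torsion-free, $A$ is maximal Cohen--Macaulay (MCM) over $R$, and $\gl A_\pp=\dim R_\pp$ for all primes $\pp$; see \cite{VdB,IW,DFI}.

For the rings considered here one always has $\gl A\geq\dim R$, cf.~\cite{GS}. This paper is about the case of equality, which we call \emph{minimal global dimension}. It includes all NCCRs, and many algebras that are not Cohen--Macaulay. Examples are the Auslander algebras of rings of finite MCM type of dimension $d\geq2$, and more generally the endomorphism rings of $n$-cluster tilting modules with $n<d$ \cite{Iyama,Leuschke}. Every normal toric ring has a NCR of minimal global dimension \cite{FMS}, whereas it can have a NCCR only if it is $\Q$-Gorenstein \cite{DITW}.

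Dao, Faber and Ingalls ask what can be said about the centre of a ring of finite global dimension \cite[Question 1.3]{DFI}, and which global dimensions occur for the NCRs of a given singularity \cite[Question 4.3]{DFI}. In particular they ask whether a NCR of global dimension $2$ forces the normalization to have quotient singularities \cite[Question 3.9]{DFI}. Quotient surface singularities are the two-dimensional klt singularities, so the general form of this question is the following.

\begin{Qu}\label{Qu:klt}
Is the normalized centre of an algebra of minimal global dimension of klt type?
\end{Qu}

For homologically homogeneous algebras, Stafford and Van den Bergh \cite{SV} proved that the centre has rational singularities, and Ingalls and Yasuda \cite{IY} proved that it is klt with respect to the ramification divisor. Both proofs use that the dualizing bimodule is invertible, which fails for algebras that are not Cohen--Macaulay. For general NCRs, Dao, Iyama, Takahashi and Vial \cite{DITV} obtained rationality for surfaces and for certain standard graded rings.

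Our second question is quantitative. A quotient singularity $V/G$ has a NCCR of rank $|G|$, and its multiplicity and embedding dimension are bounded in terms of $\dim V$ and $|G|$ by Noether's degree bound. In general there is no group, but there is still the rank of $M$.

\begin{Qu}\label{Qu:bounded}
Does the rank of a NCCR bound the singularity that it resolves?
\end{Qu}

We answer both questions positively. Over an algebraically closed field of characteristic zero, our results are as follows.

\begin{enumerate}[leftmargin=*]
\item Let $A$ be finite over a finitely generated centre $Z$, with $\gl A=\dim Z=d$. Then the normalization $X$ of any $d$-dimensional component of $\Spec Z$ is of klt type. The boundary $\Delta$ can be chosen with $(2N^2)!\,(K_X+\Delta)\sim0$, where $N$ is the PI degree of $A$ along that component (Thm.~\ref{Thm:klt}).
\item There is a constant $C(N)$, depending only on $N$, such that at a point of $X$ where $K_X$ is $\Q$-Cartier of index $e$, the normalized volume is at least $e^{-1}C(N)^{-d}$ (Thm.~\ref{Thm:volume}).
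\item Fix $d$ and $N$. The $d$-dimensional normal singularities with a NCCR of rank at most $N$ degenerate to a bounded family of Fano cones. They have bounded multiplicity and embedding dimension, and only finitely many quivers occur as quivers of these NCCRs (Thm.~\ref{Thm:bounded}).
\end{enumerate}

All three statements fail for global dimension $d+1$ (Examples \ref{Ex:sharp} and \ref{Ex:scroll}). For endomorphism rings, a valuative form of (1) holds in every characteristic (Thm.~\ref{Thm:valuative}). The converse of (1) is not addressed here beyond Example \ref{Ex:sharp}, and our proof gives no explicit value for $C(N)$.

The idea of testing a singularity at a valuation, by enlarging $A$ to a maximal order and using Hochschild theory, comes from \cite{SV}. In place of their dualizing bimodule we use the top cohomology $\Theta$ of the inverse dualizing complex of \cite{VdB98,Keller}. It need not be invertible, but it computes top Hochschild cohomology. We pair it with a cup product of derivations; related products give Oppermann's lower bounds for representation dimension \cite{Oppermann}. The two theorems come from two ways of making one factor of this product small. For (1) we choose a lattice that is stable under both $A$ and $\Theta$, as in the theory of the joint spectral radius \cite{RS}. For (2) we prove that matrices with nearly constant traces are conjugate to nearly constant matrices. The passage from (2) to (3) uses the work of Xu and Zhuang \cite{XZstable,XZbounded}.

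Section \ref{Sec:theta} constructs $\Theta$ and proves the basic estimate, Prop.~\ref{Prop:key}. Section \ref{Sec:klt} answers Question \ref{Qu:klt} and gives applications to NCRs and to the global spectrum. Section \ref{Sec:bounded} answers Question \ref{Qu:bounded}.

\subsection{Conventions and notation}

The field $k$ is algebraically closed, and of characteristic zero unless we say otherwise. By $A$ we denote a $k$-algebra that is a finite module over its centre $Z$, where $Z$ is finitely generated over $k$. We put $A^e=A\otimes_kA^{\rm op}$, and $\HH^*$ is Hochschild cohomology over $k$. The reduced trace of a central simple algebra is written $\tr$.

For a prime divisor $F$ over a normal variety $X$, the log discrepancy of a pair $(X,\Delta)$ at $F$ is denoted by $\ld(F;X,\Delta)$, and by $\ld(F;X)$ if $\Delta=0$. We say that $X$ is \emph{of klt type} if $(X,\Delta)$ is klt for some effective $\Q$-divisor $\Delta$. In characteristic zero such an $X$ has rational singularities, and it is klt if $K_X$ is $\Q$-Cartier. Our reference for these notions is \cite{KM}.

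\section{Algebras of minimal global dimension and top Hochschild cohomology}\label{Sec:theta}

In this section $k$ may have any characteristic. We first describe an algebra of minimal global dimension in codimension one. The next lemma is well known, and we include its short proof.

\begin{Lem}\label{Lem:drop}
If $\gl A<\infty$, then $\gl A_\pp+\dim Z/\pp\leq\gl A$ for every prime $\pp$ of $Z$.
\end{Lem}

\begin{proof}
It suffices to show that $\gl A_\qq>\gl A_\pp$ for $\pp\subsetneq\qq$. The number $g=\gl A_\pp$ is the projective dimension of a simple $A_\pp$-module. Write this module as $L_\pp$ for a finitely generated $A$-submodule $L$. Then $\Ext^g_A(L,A)$ is nonzero at $\pp$, hence at $\qq$. An element $z\in\qq\setminus\pp$ acts injectively on $L$, and by Nakayama's lemma it does not act surjectively on $\Ext^g_A(L,A)_\qq$. Therefore $\Ext^{g+1}_A(L/zL,A)_\qq\neq0$.
\end{proof}

\begin{setup}\label{Setup}
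Assume that $\gl A=d\geq1$, and let $\qq$ be a minimal prime of $Z$ with $\dim Z/\qq=d$. Let $R$ be the normalization of $Z/\qq$, and put $X=\Spec R$. By Lemma \ref{Lem:drop} the ring $E=A_\qq$ is semisimple. Its centre $Z_\qq$ is local, so it is the fraction field $K$ of $R$, and $E$ is central simple over $K$. Let $N$ be the degree of $E$. If $\operatorname{char}k>0$, we assume in addition that $E\cong\Mat_N(K)$.
\end{setup}

We do not assume that $A$ is prime or torsion-free. We use the same letter for an element of $A$ and for its image in $E$.

\begin{Lem}\label{Lem:codim1}
Let $\pp$ be a height one prime of $R$, with preimage $\pp_0$ in $Z$. Then $Z_{\pp_0}=R_\pp$, and $A_\pp:=A_{\pp_0}$ is a hereditary $R_\pp$-order in $E$ with $\tr(A_\pp)=R_\pp$.
\end{Lem}

\begin{proof}
Since $\dim Z/\pp_0=d-1$, the ring $A_{\pp_0}$ is hereditary. It is not artinian, and it is indecomposable because its centre is local. Hence it is prime \cite[5.4.6]{MR} and its centre is a Dedekind domain \cite[13.9.16]{MR}. So $Z_{\pp_0}$ is a discrete valuation ring of $K$, and it equals $R_\pp$. In characteristic zero, $\tr(1)=N$ is a unit. If $E$ is split, then the completion of $A_\pp$ contains an idempotent of rank one, by \cite[39.14]{Reiner}.
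\end{proof}

Put $\Lambda=\bigwedge^d\Der_k(K)$ and $\Lambda_\pp=\bigwedge^d\Der_k(R_\pp)$, so that
\[
H^0(X,-mK_X)=\bigcap_{\operatorname{ht}\pp=1}\Lambda_\pp^{\otimes m}\subset\Lambda^{\otimes m}.
\]
For a field extension $\KK/K$ we write $E_\KK=E\otimes_K\KK$ and $\Lambda_\KK=\Lambda\otimes_K\KK$.

Let $B$ be an $R_\pp$-module, regarded as a symmetric $Z$-bimodule. Hochschild cohomology is compatible with central localization, so the Hochschild--Kostant--Rosenberg theorem gives
\begin{equation}\label{Eq:HKR}
\HH^d(Z,B)=\HH^d(R_\pp,B)=B\otimes_{R_\pp}\Lambda_\pp ,
\end{equation}
and cup products of derivations correspond to wedge products. Since $E$ is separable over $K$, restriction of cochains identifies $\HH^d(A,E_\KK)=\HH^d(E,E_\KK)$ with the centralizer of $E$ in $\HH^d(K,E_\KK)=E_\KK\otimes_K\Lambda$. We obtain an identification
\begin{equation}\label{Eq:generic}
\HH^d(A,E_\KK)=\Lambda_\KK ,
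\end{equation}
under which the class $\lambda\in\Lambda_\KK$ restricts to $1\otimes\lambda$ on $Z$.

\begin{Lem}\label{Lem:theta}
There is an $A$-subbimodule $\Theta\subset E\otimes_K\Lambda$, finitely generated over $Z$, with the following property. For every field extension $\KK/K$ and every $A$-subbimodule $B\subset E_\KK$, the image of
\[
\HH^d(A,B)\longrightarrow\HH^d(A,E_\KK)=\Lambda_\KK
\]
is the additive group $\tr(B\Theta)$ generated by the elements $\tr(b\theta)$ with $b\in B$ and $\theta\in\Theta$.
\end{Lem}

\begin{proof}
The ring $A^e$ is finite over $Z\otimes_kZ$. Its simple modules are finite dimensional, hence of the form $S\otimes_kS'$ for simple right and left $A$-modules $S$ and $S'$. Since $\Tor^{A^e}_i(A,S\otimes_k S')=\Tor_i^A(S,S')$ vanishes for $i>d$, the bimodule $A$ has a resolution of length $d$ by finitely generated projective $A^e$-modules. Put $T=\Ext^d_{A^e}(A,A^e)$. Then
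\[
\HH^d(A,B)=T\otimes_{A^e}B,
\]
naturally in the bimodule $B$. The left and right actions of $Z$ agree on $A$, hence on $T$, and $T$ is finitely generated over $Z$.

The localization $T_\qq$ is an $E\otimes_KE^{\rm op}$-module, so $T_\qq=E\otimes_KW$ for a $K$-vector space $W$. The reduced trace identifies $T\otimes_{A^e}E=T_\qq/[E,T_\qq]$ with $W$. By \eqref{Eq:generic} we may therefore identify $W$ with $\Lambda$, in such a way that $T\otimes_{A^e}E_\KK\to\Lambda_\KK$ is given by $\theta\otimes b\mapsto\tr(b\theta)$. Let $\Theta$ be the image of $T$ in $T_\qq$.
\end{proof}

The next two propositions bound $\Theta$ from above and from below.

\begin{Prop}\label{Prop:regular}
For every height one prime $\pp$ of $R$ one has $\Theta\subset A_\pp\otimes_{R_\pp}\Lambda_\pp$.
\end{Prop}

\begin{proof}
Let $B=\{b\in E:\tr(bA_\pp)\subset R_\pp\}$ be the dual of the lattice $A_\pp$ for the trace form. It is an $A$-bimodule, and $B\cap K=R_\pp$ by Lemma \ref{Lem:codim1}. An element $\lambda\in\tr(B\Theta)$ comes from $\HH^d(A,B)$. Restricting to $Z$ and using \eqref{Eq:HKR}, we find $1\otimes\lambda\in B\otimes\Lambda_\pp$, that is, $\lambda\in\Lambda_\pp$. Thus $\tr(B\Theta)\subset\Lambda_\pp$. The dual of $B$ is $A_\pp$, which gives the claim.
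\end{proof}

Derivations are applied to matrices entry by entry.

\begin{Prop}\label{Prop:key}
Let $\KK/K$ be a field extension, $\calo\subset\KK$ a $k$-subalgebra and $I\subset\calo$ an ideal. Fix an isomorphism of $\KK$-algebras $E_\KK=\Mat_N(\KK)$ under which $A$ maps into $\Mat_N(\calo)$. Let $\partial_1,\dots,\partial_d$ be $k$-derivations of $\KK$ that preserve $\calo$, and assume that $\partial_1(A)\subset\Mat_N(I)$. Then
\[
\partial_1|_K\wedge\dots\wedge\partial_d|_K\ \in\ \tr\bigl(\Mat_N(I)\,\Theta\bigr).
\]
\end{Prop}

\begin{proof}
Each map $a\mapsto\partial_i(a)$ is a derivation from $A$ to $\Mat_N(\calo)$. Their cup product
\[
(a_1,\dots,a_d)\longmapsto\partial_1(a_1)\cdots\partial_d(a_d)
\]
is a Hochschild cocycle with values in the bimodule $\Mat_N(I)$. Restriction to $Z$ shows that its class in \eqref{Eq:generic} is $\partial_1|_K\wedge\dots\wedge\partial_d|_K$. Now apply Lemma \ref{Lem:theta}.
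\end{proof}

\section{Minimal global dimension and klt singularities}\label{Sec:klt}

We now apply Prop.~\ref{Prop:key} to the logarithmic derivations along a divisor. Coefficients of characteristic polynomials of products of elements of $\Theta$ are anti-pluricanonical sections on $X$, and these supply the boundary.

\subsection{Logarithmic derivations}\label{Sub:log}

Let $F$ be a prime divisor on a normal birational model $W$ of $X$. Near a general point of $F$ choose \'etale coordinates $t=t_1,t_2,\dots,t_d$ on $W$ with $F=\{t=0\}$. The completion of $K$ at $F$ is $\kappa((t))$, where the coefficient field $\kappa$ is finite and separable over $k(t_2,\dots,t_d)$.

In characteristic zero let $\KK=\bigcup_r\overline\kappa((t^{1/r}))$ be the Puiseux field, which is algebraically closed. In positive characteristic let $\KK=\kappa((t))$. In both cases $\KK$ splits $E$. Let $v$ be the $t$-adic valuation of $\KK$, and $(\calo,\nn)$ its valuation ring. The derivations
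\[
\partial_1=t\frac{\partial}{\partial t},\qquad\partial_i=\frac{\partial}{\partial t_i}\quad(2\leq i\leq d)
\]
act on $\KK$ term by term, and they satisfy
\begin{equation}\label{Eq:log}
v(\partial_ix)\geq v(x)\quad\text{for all }x\in\KK,\qquad\qquad\partial_1(\calo)\subset\nn .
\end{equation}
Put $\lambda=\partial_1\wedge\dots\wedge\partial_d\in\Lambda$. A nonzero $\sigma\in H^0(X,-mK_X)$ is also a rational section of $-mK_W$, and $K_W+\frac1m\dv_W\sigma$ is the pull-back of $K_X+\frac1m\dv\sigma$. Hence
\begin{equation}\label{Eq:ld}
\ld\bigl(F;X,\tfrac1m\dv\sigma\bigr)=-\tfrac1m\,v(\sigma/\lambda^m).
\end{equation}

\begin{Lem}\label{Lem:shirshov}
Let $\calo$ be any valuation ring, with fraction field $\KK$, and let $S\subset\Mat_N(\KK)$ be a finite set. Assume that every product of at most $2N$ elements of $S$ has characteristic polynomial in $\calo[T]$. Then $gSg^{-1}\subset\Mat_N(\calo)$ for some $g\in\GL_N(\KK)$.
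\end{Lem}

\begin{proof}
Shirshov's theorem \cite[\S4.2]{Rowen} says that a finitely generated algebra over a commutative ring, satisfying a monic multilinear identity of degree $m$, is a finite module if all words of length at most $m$ in the generators are integral. The algebra $\calo\langle S\rangle$ satisfies the standard identity of degree $2N$, so it is a finite $\calo$-module. Then $\calo\langle S\rangle\cdot\calo^N$ is a finitely generated torsion-free, hence free, $\calo$-module. It spans $\KK^N$ and is stable under $S$.
\end{proof}

\subsection{The centre is of klt type}

\begin{Thm}\label{Thm:valuative}
In Setup \ref{Setup}, in any characteristic, put $n=(2N^2)!$. For every prime divisor $F$ over $X$ there is a nonzero $\sigma\in H^0(X,-nK_X)$ with $\ld(F;X,\frac1n\dv\sigma)>0$.
\end{Thm}

\begin{proof}
Suppose not. By \eqref{Eq:ld}, and by raising sections to powers, we then have
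\begin{equation}\label{Eq:contra}
\sigma/\lambda^m\in\calo\qquad\text{for all }\sigma\in H^0(X,-mK_X)\text{ and }0\leq m\leq2N^2 .
\end{equation}
The case $m=0$ holds because $F$ has a centre on $X$.

Let $S\subset E$ be a finite set consisting of $Z$-module generators of the image of $A$ and of $\Theta/\lambda$. Consider a product of at most $2N$ elements of $S$, of which $j$ come from $\Theta/\lambda$. By Prop.~\ref{Prop:regular} it has the form $\theta/\lambda^j$, where $\theta\in A_\pp\otimes\Lambda_\pp^{\otimes j}$ for all height one primes $\pp$. So the $i$-th coefficient of its reduced characteristic polynomial is $\sigma/\lambda^{ij}$ for some $\sigma\in H^0(X,-ijK_X)$. As $ij\leq2N^2$, this coefficient lies in $\calo$ by \eqref{Eq:contra}.

By Lemma \ref{Lem:shirshov} we can identify $E_\KK$ with $\Mat_N(\KK)$ so that both $A$ and $\Theta/\lambda$ map into $\Mat_N(\calo)$. By \eqref{Eq:log}, Prop.~\ref{Prop:key} applies with $I=\nn$. It gives
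\[
\lambda\in\tr\bigl(\Mat_N(\nn)\,\Theta\bigr)\subset\nn\lambda ,
\]
a contradiction.
\end{proof}

From here on $k$ has characteristic zero, except in Example \ref{Ex:char2}.

\begin{Thm}\label{Thm:klt}
Let $A$ be a $k$-algebra that is finite over a finitely generated centre $Z$, and assume that $\gl A=\dim Z=d\geq1$. Let $X$ be the normalization of a $d$-dimensional irreducible component of $\Spec Z$, and let $N$ be the degree of $A$ at its generic point. Then there is an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is klt and $(2N^2)!\,(K_X+\Delta)\sim0$.
\end{Thm}

\begin{proof}
Put $n=(2N^2)!$, and let $V\subset H^0(X,-nK_X)$ be a finite dimensional subspace that generates this $R$-module. Choose a resolution $W\to X$ on which the linear system $\{\dv_W\sigma:\sigma\in V\}$ has a base point free moving part, and a fixed part $G$ with simple normal crossing support. Here $G$ may have negative coefficients.

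The coefficient of a prime divisor $F\subset W$ in $G$ is the least order along $F$ of a section in $H^0(X,-nK_X)$. By Thm.~\ref{Thm:valuative} it is less than $n$. For general $\sigma\in V$ we have $\dv_W\sigma=G+H$, where $H$ is smooth, has no component in common with $G$, and $G+H$ has simple normal crossing support. All coefficients of $\frac1n(G+H)$ are less than $1$. Hence $\Delta=\frac1n\dv\sigma$ has the required properties.
\end{proof}

\subsection{Applications: NCRs and the global spectrum}

The last assertion of the next corollary answers \cite[Question 3.9]{DFI} for algebras of finite type.

\begin{Cor}\label{Cor:NCR}
Let $R$ be a reduced finitely generated $k$-algebra with a NCR of global dimension $d$. Then $\dim R\leq d$, and the normalization of every $d$-dimensional component of $\Spec R$ is of klt type. If $d=2$, the normalization of $R$ has only quotient singularities.
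\end{Cor}

\begin{proof}
Let $A=\End_R(M)$ be the NCR. Its centre $Z$ is finite over $R$. At a minimal prime $\qq$ of $R$, the algebra $A_\qq$ is a nonzero matrix algebra over the field $R_\qq$. So every component of $\Spec R$ has the same normalization as a component of $\Spec Z$, and we can apply Lemma \ref{Lem:drop} and Thm.~\ref{Thm:klt}. Normal curves are smooth, and surfaces of klt type have quotient singularities \cite[Ch.~4]{KM}.
\end{proof}

Recall from \cite{DFI} that the \emph{global spectrum} $\gs(R)$ of a Cohen--Macaulay ring is the set of finite values of $\gl\End_R(M)$, where $M$ runs through the nonzero MCM modules.

\begin{Cor}\label{Cor:gs}
Let $R$ be a complete Cohen--Macaulay local $k$-algebra of dimension $d\geq2$, with residue field $k$ and an isolated singularity. Then $\gs(R)\subset[d,\infty)$. If $d\in\gs(R)$, then $R$ is the completion of a singularity of klt type. This applies in particular if $R$ has an $n$-cluster tilting module for some $1\leq n<d$.
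\end{Cor}

\begin{proof}
A MCM module $M$ is locally free on the punctured spectrum. By the algebraization theorems of Artin \cite{ArtinAlg} and Elkik \cite{Elkik}, the pair $(R,M)$ is the completion at a closed point $x$ of a normal affine variety $X$ and a coherent sheaf $M_0$. We may assume that $X$ is smooth and $M_0$ is locally free away from $x$. Then $\End(M_0)$ has global dimension $d$ at the other closed points, and the same global dimension as $\End_R(M)$ at $x$. By Lemma \ref{Lem:drop}, applied along a chain of primes ending at $x$, the latter is at least $d$. If it equals $d$, Cor.~\ref{Cor:NCR} applies. For an $n$-cluster tilting module one has $\gl\End_R(M)\leq\max(n+1,d)$ by \cite{Iyama}.
\end{proof}

\begin{ex}\label{Ex:sharp}
A rational surface singularity that is not a quotient singularity has a NCR of global dimension $3$, the reconstruction algebra \cite{IWspecial}. Its product with $\mathbb A^{d-2}$ has a NCR of global dimension $d+1$ and is not of klt type.

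The converse of Cor.~\ref{Cor:gs} fails. The vertex of the cone over a smooth complex cubic threefold is a terminal singularity, but the Grothendieck group of its local ring is not finitely generated. So its global spectrum is empty by \cite[Cor.~2.2]{DITV}.
\end{ex}

\begin{ex}\label{Ex:char2}
The splitting hypothesis in Setup \ref{Setup} cannot be dropped in positive characteristic. Let $\operatorname{char}k=2$, and let $A=k[x,y][s;\delta]$ be the Ore extension for $\delta=y^4\partial_x+x^4\partial_y$. It has global dimension $3$. Since $\delta^2=0$, the elements $u=x^2$, $w=y^2$, $z=x^5+y^5$ and $s^2$ are central. They generate the normal ring
\[
k[u,w,z,s^2]/(z^2+u^5+w^5),
\]
over which the noncommutative domain $A$ is finite of rank $4$. So this ring is the centre. It is Gorenstein, and the valuation given by the weights $(2,2,5)$ on $(u,w,z)$ has log discrepancy $-1$.
\end{ex}

\section{Boundedness}\label{Sec:bounded}

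For a closed point $x$ of a $d$-dimensional klt variety $X$, Li's \emph{normalized volume} \cite{Li} can be computed by divisors \cite{LX}:
\[
\nvol(x,X)=\inf_F\ \ld(F;X)^d\,\vol(\ord_F).
\]
Here $F$ runs through the prime divisors over $X$ with centre $x$, and
\[
\vol(v)=\lim_{s\to\infty}\frac{d!}{s^d}\,\length\bigl(\calo_{X,x}/\{f:v(f)\geq s\}\bigr).
\]
We use the following three results.

\begin{enumerate}[leftmargin=*,label=(V\arabic*)]
\item At a smooth point, $\nvol(x,X)=d^d$ \cite{dFEM,LX}.
\item If $X'\to X$ is a Galois cover of degree $e$ that is \'etale in codimension one and has a single point $x'$ over $x$, then $\nvol(x',X')=e\cdot\nvol(x,X)$ \cite{XZunique}.
\item For every klt singularity there is a valuation $v$ centred at $x$, of finite log discrepancy, such that $\Spec\gr_v\calo_{X,x}$ is a K-semistable Fano cone with the same normalized volume \cite{XZstable}. In a fixed dimension, the K-semistable Fano cones with normalized volume at least $\varepsilon>0$ form a bounded family \cite{XZbounded}.
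\end{enumerate}

\subsection{Matrices with nearly constant traces}

In Section \ref{Sec:klt} we used that $t\partial/\partial t$ is small on all of $\calo$. We now use a derivation that is small only on the centre, and the following lemma transfers this smallness to $A$. The valuation of a matrix is the least valuation of its entries. Obtaining a uniform constant from an ultraproduct is a standard device, see \cite{vdDS}.

\begin{Lem}\label{Lem:constant}
For every $N$ there is a constant $C=C(N)\geq1$ with the following property. Let $(\KK,v)$ be an algebraically closed real valued field of residue characteristic zero, with valuation ring $\calo$. Let $\partial$ be a derivation of $\KK$ with $v(\partial x)\geq v(x)$ for all $x$. Let $\delta>0$, and let $S$ be a tuple of $2N^2$ matrices in $\Mat_N(\calo)$ with
\[
v(\partial\tr w)\geq\delta\qquad\text{for every word $w$ in $S$.}
\]
Then there is $g\in\GL_N(\KK)$ such that, for all $s\in S$,
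\[
v(gsg^{-1})\geq0\qquad\text{and}\qquad v\bigl(\partial(gsg^{-1})\bigr)\geq\delta/C .
\]
\end{Lem}

\begin{proof}
Suppose that there is a counterexample for each positive integer $C$, and let $(\KK,v,\calo,\partial,\delta,S)$ be a nonprincipal ultraproduct of these. The field $\KK$ is algebraically closed, $\Q\subset\calo$, and the value group is an ordered $\Q$-vector space containing $\delta>0$. The set
\[
\pp=\{x\in\KK: v(x)\geq\delta/m\text{ for some integer }m\geq1\}
\]
is a prime ideal of $\calo$, and it is the maximal ideal of $\calo_\pp$. We shall find $g$ such that $gSg^{-1}$ has entries in $\calo$ and $\partial(gSg^{-1})$ has entries in $\pp$. There are finitely many entries, so a single integer $m$ works for all of them. By \L o\'s's theorem the conclusion of the lemma then holds with the constant $m$ in almost all factors, which is a contradiction.

The derivation $\partial$ preserves $\calo_\pp$ and $\pp$. So it acts on the algebraically closed field $L=\calo_\pp/\pp$. Its field of constants $L_0$ is algebraically closed, and $\calo_0=L_0\cap(\calo/\pp)$ is a valuation ring of $L_0$. Let $\bar S$ be the reduction of $S$ modulo $\pp$. By hypothesis the traces of all words in $\bar S$ lie in $\calo_0$.

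Over an algebraically closed field of characteristic zero, traces of words generate the invariants of tuples of matrices, and the points of the quotient variety correspond to conjugacy classes of semisimple tuples \cite{ArtinAz,Procesi}. Hence there is a semisimple tuple $S_0$ over $L_0$ with the same traces of words as $\bar S$. By Newton's identities the characteristic polynomials of words in $S_0$ have coefficients in $\calo_0$. By Lemma \ref{Lem:shirshov} we may assume that $S_0$ has entries in $\calo_0$.

Choose a composition series of $L^N$ for $\bar S$. After conjugating $S$ by an element of $\GL_N(\calo_\pp)$, its entries lie in $\calo_\pp$ and its reduction is block upper triangular with simple diagonal blocks. The entries below the block diagonal then have valuation at least $\delta/m$ for some $m$. Take $\tau$ with $v(\tau)=\delta/(mN)$, and conjugate by a diagonal matrix so that the $(i,j)$ block is multiplied by $\tau^{j-i}$. Now all entries outside the diagonal blocks lie in $\pp$.

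The reduction of the new tuple is semisimple and has the same traces of words as $S_0$. So it is conjugate to $S_0$ over $L$. Lifting the conjugating matrix to $\GL_N(\calo_\pp)$, we obtain $g$ such that $gSg^{-1}$ has entries in $\calo_\pp$ and reduces to $S_0$. Since the entries of $S_0$ lie in $\calo/\pp$ and are constants, $g$ has the required properties.
\end{proof}

We fix such constants $C(N)$, chosen to be nondecreasing in $N$.

\subsection{A lower bound for the normalized volume}

\begin{Thm}\label{Thm:volume}
Let $A$, $X$, $d$ and $N$ be as in Thm.~\ref{Thm:klt}. Let $x\in X$ be a closed point at which $K_X$ is $\Q$-Cartier of index $e$. Then $X$ is klt at $x$, and
\[
\nvol(x,X)\ \geq\ \frac{1}{e\,C(N)^d}.
\]
\end{Thm}

\begin{proof}
The first assertion follows from Thm.~\ref{Thm:klt}. Let $X'=\Spec R'$ be the index one cover of a small affine neighbourhood of $x$ \cite[\S5.2]{KM}. It is klt and \'etale over $X$ in codimension one, it has a single point $x'$ over $x$, and $\omega_{X'}$ is generated by a form $\eta$. By (V2) it suffices to show that $\nvol(x',X')\geq C^{-d}$, where $C=C(N)$.

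Let $K'$ be the function field of $X'$, and put
\[
A'=\bigcap_{\pp'}A_\pp\otimes_{R_\pp}R'_{\pp'}\ \subset\ E_{K'} ,
\]
where $\pp'$ runs through the height one primes of $R'$ and $\pp$ is the prime of $R$ below $\pp'$. This is the reflexive hull of the $R'$-order generated by $A$. So it is a finite $R'$-algebra, and $\tr(A')\subset R'$. Contraction with $\eta$ identifies $\Lambda_\pp\otimes R'_{\pp'}$ with $R'_{\pp'}$. Hence Prop.~\ref{Prop:regular} gives
\begin{equation}\label{Eq:thetaeta}
\langle\Theta,\eta\rangle\subset A'.
\end{equation}

Let $F$ be a prime divisor over $X'$ with centre $x'$. Define $\KK$, $v$, $\calo$, the $\partial_i$ and $\lambda$ as in \ref{Sub:log}, with $X'$ in place of $X$. Put
\[
\alpha=v\langle\lambda,\eta\rangle=\ld(F;X'),\qquad
\mu=\min_{f_1,\dots,f_d\in R'}v\langle\lambda,df_1\wedge\dots\wedge df_d\rangle .
\]
The positive integer $\mu$ is the Mather log discrepancy of $F$, cf.~\cite{dFEI}.

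\medskip
\emph{Step 1: $\mu\leq dC\alpha$.}
Let $\calo_F\subset K'$ be the valuation ring of $F$. The vectors $(\partial_1f,\dots,\partial_df)$ with $f\in R'$ span a submodule of $\calo_F^d$ of colength $\mu$. One of its elementary divisors has valuation at least $\mu/d$. So we can change $\partial_1,\dots,\partial_d$ by a matrix in $\GL_d(\calo_F)$ to arrange that
\[
v(\partial_1f)\geq\mu/d\qquad\text{for all }f\in R'.
\]
This changes $\lambda$ by a unit, and preserves the inequalities $v(\partial_iy)\geq v(y)$ for $y\in\KK$.

Since $A'$ is finite over $R'\subset\calo$, we can identify $E_\KK$ with $\Mat_N(\KK)$ so that $A'\subset\Mat_N(\calo)$. As $A'$ is a finitely generated $k$-algebra, the entries of all $b$ and $\partial_1b$ with $b\in A'$ lie in one noetherian ring $\overline\kappa[[t^{1/r}]]$. So the $\calo$-span of the pairs $(b,\partial_1b)$ is finitely generated, and hence free of rank at most $2N^2$. By Nakayama's lemma it is spanned by the pairs belonging to a tuple $S$ of $2N^2$ elements of $A'$.

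Words in $S$ have their traces in $R'$. Thus Lemma \ref{Lem:constant} applies to $S$ and $\partial_1$ with $\delta=\mu/d$, and yields a matrix $g$. The two expressions
\[
gbg^{-1}\qquad\text{and}\qquad\partial_1(gbg^{-1})=g\bigl(\partial_1b+[g^{-1}\partial_1g,\,b]\bigr)g^{-1}
\]
are $\calo$-linear in the pair $(b,\partial_1b)$. So the conclusion of the lemma holds for every $b\in A'$. After conjugating by $g$ we therefore have
\[
A'\subset\Mat_N(\calo),\qquad\partial_1(A')\subset\Mat_N(I),\qquad\text{where }I=\{y\in\KK:v(y)\geq\mu/(dC)\}.
\]
Now Prop.~\ref{Prop:key} and \eqref{Eq:thetaeta} give
\[
\langle\lambda,\eta\rangle\in\tr\bigl(\Mat_N(I)\,A'\bigr)\subset I .
\]
This says that $\alpha\geq\mu/(dC)$.

\medskip
\emph{Step 2: $\mu^d\vol(\ord_F)\geq d^d$.}
Choose $f_1,\dots,f_d\in R'$ that attain $\mu$. Subtracting constants, we may assume that they vanish at $x'$. They are algebraically independent, so $K'$ is finite over $k(f_1,\dots,f_d)$. The restriction $w$ of $\ord_F$ to this subfield has the form $r\cdot\ord_G$, for a prime divisor $G$ over $\mathbb A^d$ with centre the origin.

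In characteristic zero, a generator of the top forms with logarithmic pole along $G$ pulls back to a generator of the top forms with logarithmic pole along $F$. Hence $r\cdot\ld(G;\mathbb A^d)=\mu$. By (V1) we get $\mu^d\vol(w)\geq d^d$. For every $s$ the natural map
\[
k[f_1,\dots,f_d]/\{w\geq s\}\longrightarrow R'/\{\ord_F\geq s\}
\]
is injective, so $\vol(\ord_F)\geq\vol(w)$. This proves Step 2.

\medskip
Together the two steps give $\alpha^d\vol(\ord_F)\geq(\alpha/\mu)^dd^d\geq C^{-d}$ for every $F$.
\end{proof}

\subsection{NCCRs of bounded rank}

For a NCCR, the index $e$ is itself bounded by the rank. That it is finite was shown in \cite{DITW}, and the following proof is their argument with the ranks recorded.

\begin{Lem}\label{Lem:index}
Let $R$ be a normal finitely generated $k$-domain, and let $M$ be a module of rank $N$ that gives a NCCR. Then at every closed point, the canonical divisor is $\Q$-Cartier of index at most $N$.
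\end{Lem}

\begin{proof}
By Cor.~\ref{Cor:NCR}, $R$ is Cohen--Macaulay. The class group of a local ring of $R$ injects into that of its completion, so we may complete. Since $A=\End_R(M)$ is reflexive, we may replace $M$ by $M^{**}$.

The $A$-module $\Hom_R(A,\omega_R)$ is MCM, hence projective \cite{IW}. It is isomorphic to $\Hom_R(M,(M\otimes\omega_R)^{**})$, because both modules are reflexive and the trace identifies them in codimension one. So $(M\otimes\omega_R)^{**}\in\add M$. Thus twisting by $\omega_R$ permutes the isomorphism classes of indecomposable summands of $M$. Consider an orbit of length $j$, consisting of modules of rank $r$. Then $jr\leq N$, and taking determinants gives $jr[\omega_R]=0$ in the class group.
\end{proof}

By the \emph{quiver} of $A$ at a closed point we mean the Gabriel quiver of the completion of $A$ at that point, as in \cite[\S5.3]{DFI}.

\begin{Thm}\label{Thm:bounded}
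Fix $d,N\geq1$. Let $R$ range over the normal finitely generated $k$-domains of dimension $d$, let $A=\End_R(M)$ range over their NCCRs with $M$ of rank at most $N$, and let $x$ range over the closed points of $X=\Spec R$. Then:
\begin{enumerate}[leftmargin=*]
\item $X$ is klt, and $\nvol(x,X)\geq N^{-1}C(N)^{-d}$;
\item the singularities $(X,x)$ degenerate to members of a bounded family of K-semistable Fano cones;
\item the multiplicity and the embedding dimension of $\calo_{X,x}$ are bounded;
\item only finitely many quivers occur as the quiver of $A$ at $x$.
\end{enumerate}
Assertions {\rm(1)--(3)} also hold for the Gorenstein points of the varieties $X$ in Thm.~\ref{Thm:klt}, when the degree is at most $N$.
\end{Thm}

\begin{proof}
Assertion (1) follows from Thm.~\ref{Thm:volume} and Lemma \ref{Lem:index}. At a Gorenstein point the lemma is not needed. Assertion (2) follows from (1) and (V3).

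For (3), let $\mm$ be the maximal ideal of $\calo_{X,x}$. Let $R_0=\gr_v\calo_{X,x}$ be the cone from (V3), with irrelevant ideal $\mm_0$. The filtration by $v$ defines the $\mm$-adic topology by Izumi's inequality \cite{Li}, and the initial ideal of $\mm^j$ contains $\mm_0^j$. Hence
\[
\length(\calo_{X,x}/\mm^j)\leq\length(R_0/\mm_0^j)\qquad\text{for all }j .
\]
So the multiplicity and the embedding dimension are at most those of the vertex of the cone, and these are bounded by (2).

For (4), complete at $x$, and let $J$ be the Jacobson radical of $A$. The vertices of the quiver correspond to the indecomposable summands of $M$, so there are at most $N$ of them. Since $\mm A\subset J$, the number of arrows is at most
\[
\length(J/J^2)\leq\length(A/\mm^2A).
\]
The module $A$ is MCM of rank at most $N^2$. So it is generated by at most $N^2\operatorname{mult}(\calo_{X,x})$ elements, and
\[
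\length(A/\mm^2A)\leq N^2\operatorname{mult}(\calo_{X,x})\,\bigl(1+\operatorname{embdim}\calo_{X,x}\bigr).
\]
This is bounded by (3).
\end{proof}

\begin{ex}\label{Ex:scroll}
Let $R$ be the cone over the rational normal curve of degree $n\geq3$. Its reconstruction algebra \cite{IWspecial} is a NCR of rank $2$ and global dimension $3$, whose quiver has $n+2$ arrows. The multiplicity of $R$ is $n$, and its normalized volume is $4/n$. So the boundedness statements fail as soon as the global dimension exceeds the minimum by one.
\end{ex}

\begin{Rem}
The degeneration in Thm.~\ref{Thm:bounded}(2) is necessary. The pairwise non-isomorphic threefold singularities $xy=z^2-w^{2n}$, $n\geq1$, all have NCCRs of rank $2$, given by $R\oplus(x,z-w^n)$.
\end{Rem}

Let $G\subset\GL_d(k)$ be a finite group without reflections. The quotient $\mathbb A^d/G$ has normalized volume $d^d/|G|$ at the origin, and $|G|$ is the sum of the squares of the ranks of the indecomposable summands of its standard NCCR. This suggests a sharp form of Thm.~\ref{Thm:volume}, which we have not been able to prove.

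\begin{Qu}
Suppose that $M$ gives a NCCR of $X$, and let $r_1,\dots,r_s$ be the ranks of the distinct indecomposable summands of its completion at $x$. Is it true that
\[
\nvol(x,X)\geq\frac{d^d}{r_1^2+\dots+r_s^2}\ ?
\]
\end{Qu}

\end{document}
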